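# The Osgood threshold for weak–strong uniqueness for the incompressible Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an Euler flow is unique among all finite-energy admissible weak or measure-valued solutions if it can be approximated in $L^2$ by fields of bounded strain at an Osgood rate. Such a flow conserves energy and is the inviscid limit of arbitrary Leray–Hopf solutions with the same datum. On the torus we prove a converse. Together, the two results give a necessary and sufficient condition for uniqueness of every steady $L^2$ flow on the torus, in every dimension. They also show that Yudovich's 1995 condition is the exact threshold for uniqueness among admissible solutions.

## 1. Introduction

### Setting

Let $d\ge2$, and let $\Omega$ be $\mathbb R^d$ or $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$. Let $H$ be the space of divergence-free $L^2$ fields. On the torus we require mean zero, which is no loss by Galilean invariance. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and product, $P$ for the projection onto $H$, and $Sv=\frac12(\nabla v+\nabla v^T)$ for the strain. In $\|Sv\|_\infty$ we use the operator norm.

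A *subsolution* with viscosity $\nu\ge0$ and energy bound $E$ consists of a weakly continuous curve $u(t)\in H$ and a weakly-$*$ measurable family $M(t)$ of symmetric matrix-valued measures such that
$$M(t)\ge u(t)\otimes u(t),\qquad \int\operatorname{tr}M(t)\le E\quad\text{for a.e. }t,$$
$$\langle u(t)-u(0),\phi\rangle=\int_0^t\Big(\int\nabla\phi:dM+\nu\langle u,\Delta\phi\rangle\Big)dt'\quad\text{for all }\phi\in H\cap\textstyle\bigcap_mH^m .$$
Then $\|u(t)\|^2\le E$ for every $t$. Unless a viscosity is mentioned, $\nu=0$. A subsolution is *admissible* if $E=\|u(0)\|^2$. It is a *weak solution* of the Euler equations if $\nu=0$ and $M=u\otimes u$.

The first two moments of an admissible measure-valued solution [BDS] form an admissible subsolution. A Leray–Hopf solution is an admissible subsolution with viscosity $\nu$.

### Previous results

**Uniqueness.** A solution $U$ with $SU\in L^1_tL^\infty_x$ is unique among admissible weak and measure-valued solutions (Lions [L], Brenier–De Lellis–Székelyhidi [BDS]). The theorems of Yudovich [Y], Vishik [V] and Mucha–Rusin [MR] allow unbounded gradients, but compare two regular solutions.

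De Rosa, Inversi and Stefani [DIS, Theorem 1.5] proved weak–strong uniqueness for $SU\in L^1_tL^{\exp}_x$, provided that *both* solutions lie in $L^\infty_tL^{2+\sigma}_x$ for some $\sigma>0$. Their inviscid limit theorem assumes such a bound uniformly in $\nu$. Similarly, Yudovich's energy argument gives uniqueness among *bounded* admissible solutions; see [M]. In two dimensions, Galeati [G] proved uniqueness among measure-valued solutions for a residual set of $L^2$ data.

**Non-uniqueness.** Admissible solutions are non-unique for the vortex sheet (Székelyhidi [Sz]) and for power-law vortices in $C^\gamma$, $\gamma<1$, or $W^{1,p}$, $p<\infty$ (Mengual [M]). Mengual asked whether this extends to the Yudovich spaces in which Yudovich's condition fails. Cheskidov, Zeng and Zhang [CZZ] treated a large class of steady data under power-law roughness and intermittency assumptions.

Hou, Qin, Song and Zhang [HQSZ] obtained a dichotomy, with an Osgood criterion, for a special family of steady planar flows, the neutral vortex arrays. Their competing solutions have $L^p$ vorticity with $p>2$. Demmel and Wiedemann [DW] proved that admissible solutions exist for all periodic $L^2$ data. They also remarked that non-uniqueness is equivalent to the existence of a subsolution with an energy deficit.

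### New results

For $v\in H$ and $\delta>0$, define
$$\Lambda(v,\delta)=\min\{\|SV\|_\infty:\ V\in H,\ \|v-V\|\le\delta\}.$$
This is finite by density of smooth fields, and attained by weak compactness.

**Theorem 1 (uniqueness and stability).** Let $U$ be a weak solution on $[0,T]$. Suppose there are $1\le f\in L^1(0,T)$ and a nonincreasing $\lambda:(0,1]\to[1,\infty)$ such that
$$\Lambda\big(U(t),f(t)\delta\big)\le f(t)\lambda(\delta)\ \text{ for a.e. }t\text{ and all }\delta\le1,\qquad\int_0^1\frac{d\delta}{\delta\lambda(\delta)}=\infty.\tag{O}$$
If $\Omega=\mathbb R^d$, suppose also that $U\in L^1_tH^\alpha_x$ for some $\alpha\in(0,1]$. Then the following hold.

1. The energy $\|U(t)\|^2$ is constant.
2. The only admissible subsolution with datum $U(0)$ is $(U,U\otimes U)$.
3. For an admissible subsolution with viscosity $\nu\ge0$, put
$$\eta=\nu+\|u(0)-U(0)\|,\qquad y(t)=\|u(t)-U(t)\|^2+\|u(0)\|^2-\|u(t)\|^2.$$
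Then $\sup_{[0,T]}y\to0$ as $\eta\to0$, uniformly over all such subsolutions. If $\lambda(\delta)=1+\log(1/\delta)$, there is $\gamma>0$ such that $\sup y\le\eta^\gamma$ for small $\eta$.

**Theorem 2 (converse).** Let $U$ be an admissible weak solution on $\mathbb T^d\times[0,T]$. Suppose there are a set $A\subset(0,T)$ of positive measure and a nonincreasing $\lambda:(0,\delta_0]\to(0,\infty)$ such that
$$\Lambda(U(t),\delta)\ge\lambda(\delta)\ \text{ for }t\in A,\ \delta\le\delta_0,\qquad\int_0^{\delta_0}\frac{d\delta}{\delta\lambda(\delta)}<\infty.\tag{N}$$
Then there are infinitely many admissible weak solutions on $[0,T]$ with datum $U(0)$. If $d=2$ and $U\in L^\infty_tW^{1,q}_x$ for some $q\in(2,\infty)$, they can be taken bounded.

**Theorem 3 (characterization for steady flows).** A steady weak solution $U\in H$ on $\mathbb T^d$ is the only admissible weak solution with datum $U$ if and only if
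$$\int_0^1\frac{d\delta}{\delta\,(1+\Lambda(U,\delta))}=\infty.\tag{1.1}$$
If $U\in H^\alpha$ for some $\alpha>0$, this is equivalent to
$$\int_0^1\frac{ds}{s\,(1+\|e^{s\Delta}SU\|_\infty)}=\infty.\tag{1.2}$$

**Corollary 4 (sharp classes).** Let $\omega\not\equiv0$ be a concave modulus of continuity, let $\Theta:[2,\infty)\to[1,\infty)$ be nondecreasing, and let $f\in L^1(0,T)$. Consider the following bounds, each paired with an integral.

- **(a)** $(U(t,x)-U(t,x'))\cdot(x-x')\ge-f(t)|x-x'|\,\omega(|x-x'|)$ for a.e. $x,x'\in\mathbb R^d$, with $\int_0^1 dr/\omega(r)$. On $\mathbb R^d$ assume also $U\in L^1_tH^\alpha_x$.
- **(b)** $\|SU(t)\|_{L^p}\le f(t)\Theta(p)$ for all $p\ge2$, with $\int_2^\infty dp/\Theta(p)$.
- **(c)** $\|\operatorname{curl}U(t)\|_{L^p}\le f(t)\Theta(p)$ for all $p\ge2$, with $\int_2^\infty dp/(p\,\Theta(p))$.

If the integral diverges, Theorem 1 applies to every weak solution satisfying the bound. If it converges, some steady flow on $\mathbb T^d$ satisfies the bound with constant $f$ and is the datum of infinitely many bounded admissible weak solutions.

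The strain hypothesis of [DIS] implies (b) with $\Theta(p)=p$. Thus all the $L^{2+\sigma}$ assumptions can be removed from their theorems on uniqueness, energy conservation and the inviscid limit, and the power rate of convergence is retained. For uniqueness and convergence, $L^{\exp}$ can moreover be replaced by any Osgood class. Part (c) answers the periodic version of Mengual's question.

**Scope.** On $\mathbb R^d$ we need the $H^\alpha$ assumption, which is automatic in (b) and (c) but is not needed in [BDS]. For unsteady flows, (O) and (N) are not exhaustive. The additional solutions in Theorem 2 carry no vorticity bounds, so we do not address non-uniqueness within $L^p$ vorticity classes. The examples in (a) and (b) serve to show that Theorem 1 is optimal, and we claim no priority over [HQSZ] for the existence of such examples.

**Borrowed ideas.** Comparison with a regularized solution at an adapted scale is familiar from [V, CK]. We use the energy flux of [CET, CCFS] and the Gaussian stress formula of [J]. Convex optimization over subsolutions appears in [Br], and restarting and averaging subsolutions in [DW]. The example in (c) is a singular Bahouri–Chemin state [BC], in the spirit of [EH].

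## 2. Estimates for the heat regularization

Let $\rho_s$ be the heat kernel and write $v_s=e^{s\Delta}v$. For $v\in H$ and $0<s\le1$, set
$$\tau_s(v)=(v\otimes v)_s-v_s\otimes v_s\ge0,\qquad\sigma_s(v)^2=\int\operatorname{tr}\tau_s(v)=\|v\|^2-\|v_s\|^2,$$
$$F_s(v)=P\operatorname{div}\tau_s(v),\qquad\Pi_s(v)=\int\tau_s(v):Sv_s .$$
By Plancherel, $\sigma_s$ is a seminorm, and for $0<\alpha\le1$,
$$\|v-v_s\|\le\sigma_s(v)\le\min\{\|v\|,(2s)^{\alpha/2}\|v\|_{\dot H^\alpha}\}.\tag{2.1}$$
Plancherel also gives Korn's inequality $\|\nabla v\|\le C\|Sv\|$. Since $\tau_s\ge0$,
$$|\Pi_s(v)|\le\|Sv_s\|_\infty\,\sigma_s(v)^2.\tag{2.2}$$
Young's inequality and $\|\nabla\rho_s\|\le Cs^{-1/2-d/4}\le Cs^{-d}$ give, for $v,w$ in a bounded subset of $H$,
$$\|Sv_s-Sw_s\|_\infty+\|F_s(v)-F_s(w)\|+|\Pi_s(v)-\Pi_s(w)|\le Cs^{-d}\|v-w\|.\tag{2.3}$$

Finally, put
$$g_v(s)=\|\nabla v_s\|,\qquad\mathcal Ag(s)=\int_0^1g(\theta s)\big(1+\log\tfrac1\theta\big)d\theta.$$
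The function $g_v$ is nonincreasing and $\int_0^\infty g_v^2\le\frac12\|v\|^2$. By Minkowski's inequality, $\mathcal A$ is bounded on $L^2(0,\infty)$.

**Lemma 5.** If $V\in H$ and $SV\in L^\infty$, then
$$\|F_s(V)\|\le2\|SV\|_\infty\,\sigma_s(V),\qquad|\Pi_s(V)|\le C\|SV\|_\infty\,s\,g_V(s)\,\mathcal Ag_V(s).$$

*Proof.* As in [DIS, Lemma 3.1], we have
$$\operatorname{div}(V\otimes V)=2(SV)V-\tfrac12\nabla|V|^2.$$
To see this, apply the identity to $V_r$ and let $r\to0$. Hence
$$F_s(V)=2P\big[((SV)V)_s-(SV)_sV_s\big].$$
At a point $x$, the bracket equals $\int\rho_s(x-x')\,SV(x')\,(V(x')-V_s(x))\,dx'$. By Cauchy–Schwarz its length is at most $\|SV\|_\infty(\operatorname{tr}\tau_s(V)(x))^{1/2}$. This proves the first bound.

Differentiating $e^{(s-r)\Delta}(V_r\otimes V_r)$ in $r$ gives
$$\tau_s(V)=2\sum_i\int_0^se^{(s-r)\Delta}(\partial_iV_r\otimes\partial_iV_r)\,dr.$$
Therefore
$$\Pi_s(V)=2\sum_i\int_0^s\big\langle\partial_iV_r,(SV_{2s-r})\,\partial_iV_r\big\rangle\,dr.$$
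Since $\partial_r\nabla V_r=2\nabla\operatorname{div}e^{r\Delta}SV$ is bounded by $C\|SV\|_\infty/r$,
$$\|\nabla(V_r-V_s)\|_\infty\le C\|SV\|_\infty\log(s/r).$$
Split the last factor in the formula for $\Pi_s$ as $\partial_iV_s+\partial_i(V_r-V_s)$. For the first part use $\|SV_{2s-r}\|_\infty\le\|SV\|_\infty$. For the second use $\|SV_{2s-r}\|\le g_V(s)$. The integrand is then at most
$$C\|SV\|_\infty\,g_V(r)\,g_V(s)\,(1+\log(s/r)),$$
which proves the second bound. ∎

## 3. Proof of Theorem 1

Constants may depend on $d,\alpha,T,\|f\|_{L^1}$ and $\sup_t\|U(t)\|$. Increasing $f$ preserves (O), so on $\mathbb R^d$ we assume $f\ge\|U\|_{H^\alpha}$. The field $U_s$ is Lipschitz in time with values in every $H^m$, and
$$\partial_tU_s+P(U_s\cdot\nabla U_s)=-F_s(U),\qquad\frac d{dt}\|U_s\|^2=2\Pi_s(U).\tag{3.1}$$

### Step 1. Scales

For $k\ge1$ put
$$N=2d+1,\quad L_k=2^k,\quad s_k=e^{-L_k},\quad\lambda_k=\lambda(s_k^{2N}),\quad a_k(t)=\sigma_{s_k}(U(t)).$$
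Thus $s_{k+1}=s_k^2$. The part of the integral in (O) over $[s_{k+1}^{2N},s_k^{2N}]$ is at most $2NL_k/\lambda_k$. Hence
$$\sum_kL_k/\lambda_k=\infty.\tag{3.2}$$
By (O), for a.e. $t$ and every $k$, one of the following holds:

- **(I)** $f(t)>s_k^{-N}$;
- **(II)** there is $V\in H$ with $\|U(t)-V\|\le s_k^N$ and $\|SV\|_\infty\le f(t)\lambda_k$.

Let $e_k(t)=\int_{s_{k+1}}^{s_k}g_{U(t)}\,\mathcal Ag_{U(t)}\,ds$, so that $\sum_ke_k(t)\le C$. We claim that for a.e. $t$,
$$\|SU_{s_k}\|_\infty\le C\min\{f\lambda_k,s_k^{-d}\},\qquad\|F_{s_k}(U)\|\le Cf\lambda_k(a_k+s_k),\tag{3.3}$$
$$\frac1{L_k}\int_{s_{k+1}}^{s_k}|\Pi_s(U)|\frac{ds}s\le Cf\,\frac{\lambda_k}{L_k}(e_k+s_k)+Cfs_k.\tag{3.4}$$

The bound $\|SU_{s_k}\|_\infty\le Cs_k^{-d}$ is (2.3) with $w=0$. In case (I), the same inequality bounds all three left-hand sides by $Cs_k^{-2d}\le Cfs_k$.

In case (II), replacing $U$ by $V$ changes the left-hand sides by at most $Cs_k^{N-2d}=Cs_k$. Now apply Lemma 5. We have $\sigma_{s_k}(V)\le a_k+s_k$. Also, $g_V\le g_U+g_{U-V}$ and the boundedness of $\mathcal A$ give $\int_{s_{k+1}}^{s_k}g_V\mathcal Ag_V\le e_k+Cs_k$. This proves the claim.

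### Step 2. Energy conservation

The numbers $b_k=\int_0^Tf(e_k+s_k)\,dt$ are summable. By (3.2), $\liminf_k b_k\lambda_k/L_k=0$.

Integrate (3.4) in time, noting that $\int_{s_{k+1}}^{s_k}ds/s=L_k$. We obtain $\int_0^T|\Pi_s(U)|\,dt\to0$ along a sequence $s\to0$. By (3.1), $\|U(t)\|=\|U(0)\|$ for every $t$. In particular, $U\in C([0,T];H)$.

### Step 3. A bound uniform in time at most scales

Let $\beta=1/16$ on $\mathbb T^d$ and $\beta=\alpha/16$ on $\mathbb R^d$. For all large $k$ with $\lambda_k\le L_k^2$,
$$a_k(t)\le f(t)s_k^{4\beta}\quad\text{for a.e. }t.\tag{3.5}$$
On $\mathbb R^d$ this follows from (2.1). On $\mathbb T^d$ it is immediate in case (I). In case (II), (2.1) and Korn's inequality give $a_k\le s_k^N+Cs_k^{1/2}f\lambda_k$, which suffices.

Since $f$ is only integrable, we need to remove it from (3.5). Define
$$\mathcal G=\Big\{k:\ \sup_{[0,T]}a_k\le s_k^{2\beta}\Big\}.$$
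We claim that
$$\sum_{k\notin\mathcal G}L_k/\lambda_k<\infty.\tag{3.6}$$

The indices with $\lambda_k>L_k^2$ contribute a finite sum. Let $k\notin\mathcal G$ be large, with $\lambda_k\le L_k^2$. By Step 2, $a_k^2=\|U(0)\|^2-\|U_{s_k}\|^2$ is Lipschitz. By (3.1) and (2.2),
$$|(\log a_k)'|\le\|SU_{s_k}\|_\infty\quad\text{where }a_k>0.$$

Since $f\le s_k^{-\beta}$ on a set of positive measure, (3.5) gives a time at which $a_k\le s_k^{3\beta}$. So there is an interval $J$ on which $a_k\ge s_k^{3\beta}$, and at whose endpoints $a_k$ takes the values $s_k^{3\beta}$ and $s_k^{2\beta}$ in some order. By (3.5), $f\ge s_k^{-\beta}$ a.e. on $J$.

Let $Z_k=\{t:s_k^{-\beta}\le f(t)\le s_k^{-d}\}$. By (3.3) and Chebyshev's inequality,
$$\beta L_k\le\int_J\|SU_{s_k}\|_\infty\le C\lambda_k\int_{Z_k}f+Cs_k^{-d}\,\big|\{f>s_k^{-d}\}\big|\le C\lambda_k\int_{Z_k}f+C.$$
Thus $L_k/\lambda_k\le C\int_{Z_k}f$ when $k$ is large. The condition $t\in Z_k$ means $\beta2^k\le\log f(t)\le d\,2^k$, so each $t$ lies in at most $1+\log_2(d/\beta)$ of the sets $Z_k$. Summing over $k$ proves (3.6).

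### Step 4. Relative energy

Let $(u,M)$ be as in part 3, with $\eta\le1$, and let $E=\|u(0)\|^2$. The function
$$y=E-2\langle u,U\rangle+\|U\|^2$$
is continuous and nonnegative, and $y(0)\le\eta^2$. Put $\varepsilon_k=s_k^{4\beta}$, so that $\varepsilon_{k-1}=\sqrt{\varepsilon_k}$.

Fix $k\in\mathcal G$ with $\nu\le s_k^2$. Set $\phi=U_{s_k}$, $w=u-\phi$, $R=M-u\otimes u\ge0$, and
$$z=E-2\langle u,\phi\rangle+\|\phi\|^2=\|w\|^2+E-\|u\|^2 .$$
Then $z$ is Lipschitz, and $z\ge\|w\|^2+\int\operatorname{tr}R$ for a.e. $t$. Using (3.1), the equation for $u$, and $\langle\phi,u\cdot\nabla\phi\rangle=0$, we find
$$z'=-2\int S\phi:(w\otimes w+R)+2\langle w,F_{s_k}(U)\rangle-2\nu\langle u,\Delta\phi\rangle.$$
The last term is at most $C\nu/s_k\le C\varepsilon_k$. By (3.3) and $a_k\le\sqrt{\varepsilon_k}$,
$$z'\le Cf\lambda_k(z+\varepsilon_k).$$
Also $\|U-\phi\|^2\le a_k^2\le\varepsilon_k$, so $y\le2z+2\varepsilon_k$ and $z\le2y+2\varepsilon_k$.

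Suppose that $t'<t''$, $y(t')=\varepsilon_k$ and $y(t'')=\varepsilon_{k-1}$. Grönwall's inequality gives
$$\sqrt{\varepsilon_k}\le10\,\varepsilon_k\exp\Big(C\lambda_k\int_{t'}^{t''}f\Big).$$
So there is $c>0$ such that, if $k$ is large,
$$\int_{t'}^{t''}f\ge cL_k/\lambda_k.\tag{3.7}$$

### Step 5. Conclusion

Let $m$ be large. By (3.2) and (3.6), there is $n>m$ with
$$c\sum_{k\in\mathcal G,\ m<k\le n}L_k/\lambda_k>\int_0^Tf.\tag{3.8}$$
Suppose $\eta\le s_n^2$, so that $y(0)\le\varepsilon_n$. If $y$ reached $\varepsilon_m$, we could apply (3.7) between the successive first hitting times of $\varepsilon_n,\varepsilon_{n-1},\dots,\varepsilon_m$. This would contradict (3.8). Hence $y<\varepsilon_m$ on $[0,T]$, which proves the convergence in part 3.

If $\eta=0$, then $y\equiv0$. Thus $u=U$ and $R=0$, which proves part 2.

Finally, let $\lambda(\delta)=1+\log(1/\delta)$. Then $L_k/\lambda_k\ge1/(2N+1)$. By (3.6), $\mathcal G$ contains all large $k$, so (3.8) holds with $n=m+n_0$ for a fixed $n_0$. Given a small $\eta>0$, choose $n$ with $s_n^4<\eta\le s_n^2$. Then $y\le\varepsilon_{n-n_0}\le\eta^{\beta2^{-n_0}}$. ∎

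## 4. Proof of Theorem 2

We study the largest energy deficit that a subsolution can have at time $t$. Any deficit can be spent as a Reynolds stress, which extracts more energy from the strain. Under (N), an arbitrarily small deficit grows to a fixed size in finite time.

### Step 1. The maximal deficit

We use three facts about subsolutions on $\mathbb T^d$.

**(F1)** Subsolutions with energy bound $E$ can be concatenated in time, and they are closed under countable convex combinations. This holds because the equation is linear in $(u,M)$ and the constraints are convex.

**(F2)** A sequence of subsolutions with bounds $E_n\to E$ has a subsequence converging to a subsolution with bound $E$, with $u^n(t)\rightharpoonup u(t)$ for every $t$. This follows from Arzelà–Ascoli, weak-$*$ compactness of the $M^n$, and weak lower semicontinuity of $\iint\chi|u\cdot\xi|^2$ for $\chi\ge0$ and $\xi\in\mathbb R^d$.

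**(F3)** Let $v\in H$, and let $R(x)$ be smooth and symmetric. There are a weakly continuous $w$ on $[0,\infty)$ and $M\ge w\otimes w$ with $w(0)=v$ and
$$\partial_tw+P\operatorname{div}(M+R)=0,\qquad\int\operatorname{tr}M(t)\le\|v\|^2-2\int_0^t\langle w,\operatorname{div}R\rangle\quad\text{for a.e. }t.$$
The same upper bound holds for $\|w(t)\|^2$ at every $t$. Indeed, the Galerkin approximations of the Euler equations with force $-\operatorname{div}R$ satisfy the corresponding energy identity, and we pass to the limit as in (F2).

Taking $R=0$ in (F3), we can *restart* any subsolution at time $t$, with energy bound $\|u(t)\|^2$ from then on.

Let $E_0=\|U(0)\|^2$, and extend $U$ past $T$ by restarting. For $E\ge E_0$, let $\mathcal S_E$ be the set of subsolutions on $[0,\infty)$ with datum $U(0)$ and bound $E$. Define
$$\mu_E(t)=\max\{E-\|u(t)\|^2:(u,M)\in\mathcal S_E\}.$$
The maximum is attained by (F2). By restarting, $\mu_E$ is nondecreasing, and $\mu_E(0)=E-E_0$.

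Average any element of $\mathcal S_E$ with $U$. The parallelogram law gives
$$\|u(t)-U(t)\|^2\le4\mu_E(t)\qquad\text{for all }(u,M)\in\mathcal S_E.\tag{4.1}$$

### Step 2. Growth of the deficit

**Lemma 6.** If $\mu_E$ is positive and differentiable at $t\in(0,T)$, then
$$\mu_E'(t)\ge\frac2{d-1}\,\mu_E(t)\,\Lambda\big(U(t),2\sqrt{\mu_E(t)}\big).$$

*Proof.* Write $\mu=\mu_E(t)$, and let $v=u(t)$ for a maximizer. We claim that every smooth $R\ge0$ with $\int\operatorname{tr}R=\mu$ satisfies
$$2\langle v,\operatorname{div}R\rangle\le\mu_E'(t).\tag{4.2}$$
We may assume that the left side is positive. Apply (F3) starting from $v$ at time $t$. By weak continuity, $\langle w,\operatorname{div}R\rangle>0$ on $[t,t+h]$ for small $h$. On this interval $(w,M+R)$ is therefore a subsolution with bound $\|v\|^2+\mu=E$.

Precede it by the maximizer and restart it at $t+h$. The result belongs to $\mathcal S_E$, so
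$$\mu_E(t+h)\ge\mu+2h\langle v,\operatorname{div}R\rangle+o(h).$$
This proves (4.2).

Now choose
$$R=\mu\,\rho_s(\cdot-x)\,\xi\otimes\xi,\qquad|\xi|=1.\tag{4.3}$$
Then (4.2) says that $Sv_s(x)\ge-\frac{\mu_E'(t)}{2\mu}I$. Since $Sv_s$ is traceless,
$$\|Sv_s\|_\infty\le(d-1)\frac{\mu_E'(t)}{2\mu}.\tag{4.4}$$
Let $s\to0$ and use (4.1). ∎

Let $E>E_0$. By Lemma 6 and (N), for a.e. $t\in A$ at which $\mu_E(t)$ is below a small constant independent of $E$,
$$\mu_E'(t)\ge c\,\mu_E(t)\,\lambda\big(\mu_E(t)^{1/16}\big).\tag{4.5}$$
The exponent $1/16$ leaves room for Step 5.

Fix $T'<T$ with $|A\cap(0,T')|>0$, and consider the intervals
$$J_k=\{t\le T':2^{-k-1}<\mu_E(t)\le2^{-k}\}.$$
Since $\log\mu_E$ is monotone, (4.5) gives, for large $k$,
$$\log2\ge\int_{J_k}\frac{\mu_E'}{\mu_E}\ge c\,|A\cap J_k|\,\lambda(2^{-k/16}).$$
By (N), the series $\sum_k1/\lambda(2^{-k/16})$ converges. Hence there is $k_0$, independent of $E$, such that
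$$\sum_{k\ge k_0}|A\cap J_k|<|A\cap(0,T')|.$$
As $\mu_E$ is positive and nondecreasing, this forces $\mu_E(T')>2^{-k_0}$. Letting $E\downarrow E_0$ and using (F2), we obtain
$$\mu_{E_0}(T')\ge2^{-k_0}>0.$$

### Step 3. A subsolution with an energy gap

Let $t_*=\inf\{t:\mu_{E_0}(t)>0\}<T$, and let $v=U(t_*)$. By (4.1) and weak continuity, every element of $\mathcal S_{E_0}$ has $u(t_*)=v$.

We claim that there is a subsolution on $[t_*,\infty)$ with datum $v$ such that
$$\int\operatorname{tr}M(t)\le\min\{\|v\|^2,\ E_0-m(t)\},\tag{4.6}$$
where $m$ is nondecreasing and positive for $t>t_*$.

If $\|v\|^2<E_0$, restart at $t_*$. Otherwise, take times $t_j\downarrow t_*$ with $t_j>t_*$. Take a maximizer for $\mu_{E_0}(t_j)$ and restart it at $t_j$. The convex combination of these subsolutions with weights $2^{-j}$, $j\ge1$, satisfies (4.6) with $m(t)=\sum_{t_j<t}2^{-j}\mu_{E_0}(t_j)$.

### Step 4. Passage to weak solutions

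We use the convex integration theorem of De Lellis and Székelyhidi [DS, Proposition 2], in the periodic form [W, Theorem 2]. In the notation used there, the matrix variable is the traceless part of $\bar M$, and $\bar e=\frac12\operatorname{tr}\bar M$.

> Let $(\bar u,\bar M)$ be smooth on $\mathbb T^d\times(0,\infty)$, with $\bar M$ symmetric, $\bar M>\bar u\otimes\bar u$, and $\partial_t\bar u+P\operatorname{div}\bar M=0$. Suppose that $\bar u:[0,\infty)\to H$ is weakly continuous and that $\operatorname{tr}\bar M:[0,\infty)\to L^1$ is bounded and continuous. Then there is a weak solution $w$ with $w(0)=\bar u(0)$ and $|w(t,x)|^2=\operatorname{tr}\bar M(t,x)$ for every $t>0$ and a.e. $x$.

Translate time so that $t_*=0$, and let $(u,M)$ satisfy (4.6). Take a smooth, locally finite partition of unity $(\chi_j)$ on $(0,\infty)$ with compact supports. Let $(u^j,M^j)$ be the convolution of $(u,M)$ with a smooth probability density supported in $\{|x|\le\ell_j,\ 0\le t\le\ell_j\}$, where $\ell_j\le\frac12\min\operatorname{supp}\chi_j$. Set
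$$\bar u=\sum_j\chi_ju^j,\qquad Q=-2S\Delta^{-1}\sum_j\chi_j'u^j=-2S\Delta^{-1}\sum_j\chi_j'(u^j-u).$$
Then $Q$ is smooth and traceless, and $\operatorname{div}Q=-\sum_j\chi_j'u^j$.

Choose a smooth $\kappa$ on $(0,\infty)$ with $0<\kappa(t)\le c_d\min\{1,t,m(t/2)\}$, where $c_d$ is a small dimensional constant. Since $u$ is continuous with values in $H^{-1}$, we can choose the $\ell_j$ so small that $\|Q(t)\|\le\kappa(t)$ for all $t>0$. For $0<\theta\le1$, put
$$\bar M^\theta=\sum_j\chi_jM^j+Q+(Q:Q+\theta\kappa^2)^{1/2}I.$$
Then $\partial_t\bar u+P\operatorname{div}\bar M^\theta=0$. Jensen's inequality and (4.6) give
$$\bar M^\theta>\bar u\otimes\bar u,\qquad\int\operatorname{tr}\bar M^\theta(t)\le\min\{\|v\|^2+t,\ E_0\}.$$

As $t\to0$ we have $\bar u(t)\rightharpoonup v$ and $\|\bar u(t)\|\le\|v\|$, so the convergence is strong. The nonnegative function $\operatorname{tr}\bar M^\theta-|\bar u|^2$ then has integral tending to zero. Hence $\operatorname{tr}\bar M^\theta(t)\to|v|^2$ in $L^1$.

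The quoted theorem now gives weak solutions $w^\theta$ with datum $v$ and energy at most $E_0$. At each positive time their energy is strictly increasing in $\theta$. Attaching them to $U|_{[0,t_*]}$ gives infinitely many admissible weak solutions on $[0,T]$.

### Step 5. Bounded solutions in two dimensions

Suppose $d=2$ and $\|\operatorname{curl}U(t)\|_{L^q}\le K$ on $[0,T]$. Recall that $\|v\|_\infty\le C_q\|\operatorname{curl}v\|_{L^q}$ on $H$. Add to the definition of $\mathcal S_E$ the constraints
$$\|\operatorname{curl}u(t)\|_{L^q}\le K+\min\{t,T\},\qquad M\le\big(1+C_q^2(K+T)^2\big)I.$$
They are convex and closed under the limits in (F2).

In (F3), replace the Galerkin approximations by smooth two-dimensional Euler flows with mollified data, as in [DM]. The vorticity equation and compactness give a limit with $M=w\otimes w$ and
$$\|\operatorname{curl}w(t)\|_{L^q}\le\|\operatorname{curl}v\|_{L^q}+t\,\|\operatorname{curl}\operatorname{div}R\|_{L^q}.$$
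So restarting respects the new constraints. So does the proof of (4.2), provided that $\|R\|_\infty\le1$ and $\|\operatorname{curl}\operatorname{div}R\|_{L^q}\le1$.

Take $s=\mu^{1/4}$ in (4.3). Then $\|R\|_{C^2}\le C\mu s^{-2}=C\sqrt\mu$, so (4.4) holds for this $s$ when $\mu$ is small. By (2.1) and (4.1), for small $\mu$,
$$\|U(t)-v_s\|\le C\mu^{1/8}+2\mu^{1/2}\le\mu^{1/16}.$$
Thus (4.5) still holds, and the rest of Steps 2 and 3 is unchanged.

In Step 4, $M$ is now bounded. Also, $u$ is jointly continuous, because it is weakly continuous and bounded in $W^{1,q}$. Since $S\Delta^{-1}$ is bounded on $L^\infty(\mathbb T^2)$, we can arrange in addition that $\|Q\|_\infty\le1$. Then $|w^\theta|^2=\operatorname{tr}\bar M^\theta$ is bounded. ∎

## 5. Steady flows and sharp classes

### Proof of Theorem 3

If (1.1) holds, apply Theorem 1 with $f=1$ and $\lambda=1+\Lambda(U,\cdot)$. Otherwise $\Lambda(U,\delta)\to\infty$ as $\delta\to0$, and (N) holds with $\lambda=\Lambda(U,\cdot)$ and $\delta_0$ small. Then Theorem 2 applies.

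If $U\in H^\alpha$ with $\alpha\le1$, then (2.1) and (2.3) give
$$\Lambda(U,Cs^{\alpha/2})\le\|SU_s\|_\infty\le\Lambda(U,s^d)+C.$$
A change of variables shows that (1.1) and (1.2) are equivalent. ∎

### Proof of Corollary 4 when the integral diverges

In each case we verify (O) with $V=U_s$, after replacing $f$ by a larger integrable function.

**(b)** Korn's inequality gives $U\in L^1_tH^1_x$. Take $s=\delta^2$ and $p=2+\log(1/\delta)$. Then
$$\|U-U_s\|\le Cf\delta,\qquad\|SU_s\|_\infty\le C\delta^{-d/p}f\,\Theta(p)\le Cf\,\Theta(p).$$
So (O) holds with $\lambda(\delta)=\Theta(2+\log(1/\delta))$.

**(c)** This follows from (b) and the Calderón–Zygmund bound $\|\nabla U\|_{L^p}\le Cp\|\operatorname{curl}U\|_{L^p}$ for $p\ge2$.

**(a)** Replacing $\omega$ by a multiple of $\omega(r)+r$, we may assume that it is strictly increasing and $\omega(1)=1$. Fix $t$ and $x$, and let $D(h)=(U(x+h)-U(x))\cdot h$. Gaussian integration by parts on $\mathbb R^d$, together with $\operatorname{div}U=0$, gives
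$$\int D\rho_s\,dh=0,\qquad\int D\,h\,\rho_s\,dh=2s\,(U_s-U)(x),\qquad\int D\,h\otimes h\,\rho_s\,dh=8s^2\,SU_s(x).$$
In particular, $\int D\,(1+|h|^2/s)\rho_s\,dh=0$. The hypothesis implies $|D|\le D+2f|h|\omega(|h|)$. By concavity of $\omega$, it follows that
$$\int|D|\,(1+|h|^2/s)\rho_s\,dh\le Cf\sqrt s\,\omega(\sqrt s).$$
Consequently,
$$\|U-U_s\|_\infty\le Cf\,\omega(\sqrt s),\qquad\|SU_s\|_\infty\le Cf\,\omega(\sqrt s)/\sqrt s.$$

On $\mathbb T^d$, take $\delta=\omega(\sqrt s)$ and $\lambda(\delta)=\delta/\omega^{-1}(\delta)$. By Fubini's theorem,
$$\int_0^1\frac{d\delta}{\delta\lambda(\delta)}=\int_0^1\Big(\frac1{\omega(r)}-1\Big)dr=\infty.$$
On $\mathbb R^d$, use (2.1), and take $\delta=s^{\alpha/2}$ and $\lambda(\delta)=\delta^{-1/\alpha}\omega(\delta^{1/\alpha})$.

### Proof of Corollary 4 when the integral converges

It suffices to find a steady $U\in W^{1,3}(\mathbb T^2)$ that satisfies the given bound and violates (1.2). Then (N) holds, and Theorem 2 provides bounded solutions. These extend to $\mathbb T^d$ as fields independent of $x_3,\dots,x_d$.

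**(a)** Replacing $\omega$ by $\min\{\omega,r^{3/4}\}$, we may assume $\omega(r)\le Cr^{3/4}$. Take the shear flow
$$U=(\varphi(x_2),0),\qquad\varphi(r)=\operatorname{sgn}(\sin r)\,\omega(|\sin r|).$$
It has modulus of continuity $2\omega$. It lies in $W^{1,3}$, because $\omega'(r)\le\omega(r)/r\le Cr^{-1/4}$. Since $r\varphi(r)\ge0$ on $[-\pi,\pi]$, for small $s$ we have
$$\varphi_s'(0)=\int_{\mathbb R}\frac r{2s}\rho_s(r)\varphi(r)\,dr\ge c\,\frac{\omega(\sqrt s)}{\sqrt s}-C.$$
Hence the integral in (1.2) converges.

For (b) and (c), define
$$\Gamma(r)=\inf_{p\ge2}\Theta(p)\,r^{-1/(2p)}\quad(0<r\le1),\qquad\Gamma(r)=\Gamma(1)\quad(r>1).$$
On $(0,1]$, the function $\omega(r)=r\Gamma(r)$ is concave, nondecreasing and at most $\Theta(2)r^{3/4}$. The function $\Gamma$ is continuous, nonincreasing and at least $1$.

**(b)** Splitting the range of $p$ dyadically gives
$$\int_0^1\frac{dr}{\omega(r)}=\int_0^\infty\frac{dL}{\Gamma(e^{-L})}\le\sum_{j\ge1}\int_0^\infty\frac{e^{-L/2^{j+2}}}{\Theta(2^j)}\,dL=\sum_{j\ge1}\frac{2^{j+2}}{\Theta(2^j)}<\infty.$$
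The shear flow from (a) for this $\omega$ satisfies $|\nabla U|\le\Theta(p)|\sin x_2|^{-1/(2p)}$ for every $p\ge2$. Hence $\|\nabla U\|_{L^p}\le C\Theta(p)$.

**(c)** Let $\psi^0=\frac12\sin x_1\sin x_2$. Let $\mathcal K$ be the closed convex set of continuous functions on $\mathbb T^2$ that are odd in each variable and satisfy $\psi\ge\psi^0$ on $(0,\pi)^2$. For $\psi\in\mathcal K$, put $\zeta[\psi]=\operatorname{sgn}(\psi)\,\Gamma(|\psi|)$. For every $p\ge2$,
$$1\le|\zeta[\psi]|\le\Theta(p)|\psi^0|^{-1/(2p)}\ \text{ a.e.},\qquad\text{so}\qquad\|\zeta[\psi]\|_{L^p}\le C\Theta(p).$$

Since $-\Delta\psi^0\le1$, the maximum principle on $(0,\pi)^2$ shows that $\psi\mapsto(-\Delta)^{-1}\zeta[\psi]$ maps $\mathcal K$ into itself. This map is continuous by dominated convergence. Its image is bounded in $W^{2,3}$, hence precompact in $C^0$. Schauder's theorem gives a fixed point $\psi\in W^{2,3}\subset C^1$.

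Let $U=\nabla^\perp\psi$ and $\zeta=\zeta[\psi]=-\operatorname{curl}U$. The flow is steady, because
$$U\cdot\nabla U=\nabla\Big(\tfrac12|U|^2+\int_0^{|\psi|}\Gamma(r)\,dr\Big).$$

We have $x_1x_2\,\zeta\ge0$ on $(-\pi,\pi)^2$, and $|\psi(x)|\le C|x|$. Therefore, for $0<r\le1$,
$$\partial_1\partial_2\zeta_r(0)=\int_{\mathbb R^2}\frac{x_1x_2}{4r^2}\rho_r\,\zeta\,dx\ge\frac cr\,\Gamma(C\sqrt r)-C.$$
Here the disc $|x|\le\sqrt r$ gives the main term, and the complement of the square gives $O(1)$.

Now $\psi_s=\psi_1+\int_s^1\zeta_r\,dr$. Take $s=e^{-L}$ with $L$ large, and keep the main term only for $r\in[s,\sqrt s]$. This gives
$$\|SU_s\|_\infty\ge\partial_1\partial_2\psi_s(0)\ge cL\,\Gamma(e^{-L/8})-C.$$
Separating the cases $p\ge\sqrt L$ and $p<\sqrt L$ in the definition of $\Gamma$, we get
$$\Gamma(e^{-L})\ge\min\{\Theta(\sqrt L),\ e^{\sqrt L/2}\}.$$
Hence $\int^\infty dp/(p\,\Theta(p))<\infty$ implies $\int^\infty dL/(L\,\Gamma(e^{-L/8}))<\infty$. So the integral in (1.2) converges. ∎

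## References

- [BC] H. Bahouri, J.-Y. Chemin, Équations de transport relatives à des champs de vecteurs non-lipschitziens et mécanique des fluides, *Arch. Ration. Mech. Anal.* 127 (1994).
- [Br] Y. Brenier, The initial value problem for the Euler equations of incompressible fluids viewed as a concave maximization problem, *Comm. Math. Phys.* 364 (2018).
- [BDS] Y. Brenier, C. De Lellis, L. Székelyhidi Jr., Weak-strong uniqueness for measure-valued solutions, *Comm. Math. Phys.* 305 (2011).
- [CCFS] A. Cheskidov, P. Constantin, S. Friedlander, R. Shvydkoy, Energy conservation and Onsager's conjecture for the Euler equations, *Nonlinearity* 21 (2008).
- [CZZ] A. Cheskidov, Z. Zeng, D. Zhang, Admissible solutions of the Euler equations, arXiv:2610.22491.
- [CET] P. Constantin, W. E, E. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, *Comm. Math. Phys.* 165 (1994).
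- [CK] E. Cozzi, J. Kelliher, Vanishing viscosity in the plane for vorticity in borderline spaces of Besov type, *J. Differential Equations* 235 (2007).
- [DS] C. De Lellis, L. Székelyhidi Jr., On admissibility criteria for weak solutions of the Euler equations, *Arch. Ration. Mech. Anal.* 195 (2010).
- [DW] J. Demmel, E. Wiedemann, Global existence of admissible weak solutions for the incompressible Euler equations, arXiv:2612.15427.
- [DIS] L. De Rosa, M. Inversi, G. Stefani, Weak-strong uniqueness and vanishing viscosity for incompressible Euler equations in exponential spaces, arXiv:2204.12779.
- [DM] R. DiPerna, A. Majda, Concentrations in regularizations for 2-D incompressible flow, *Comm. Pure Appl. Math.* 40 (1987).
- [EH] T. Elgindi, Y. Huang, Regular and singular steady states of the 2D incompressible Euler equations near the Bahouri–Chemin patch, arXiv preprint (2022).
- [G] L. Galeati, The 2D Euler equations are well-posed for generic initial data in $L^2$, arXiv:2604.14100.
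- [HQSZ] T. Y. Hou, X. Qin, P. Song, W. Zhang, A sharp uniqueness-nonuniqueness dichotomy for neutral vortex arrays in 2D Euler equations, arXiv:2610.40552.
- [J] P. Johnson, Energy transfer from large to small scales in turbulence by multiscale nonlinear strain and vorticity interactions, *Phys. Rev. Lett.* 124 (2020).
- [L] P.-L. Lions, *Mathematical Topics in Fluid Mechanics*, Vol. 1, Oxford, 1996.
- [M] F. Mengual, Non-uniqueness of admissible solutions for the 2D Euler equation with $L^p$ vortex data, arXiv:2304.09578.
- [MR] P. Mucha, W. Rusin, Zygmund spaces, inviscid limit and uniqueness of Euler flows, *Comm. Math. Phys.* 280 (2008).
- [Sz] L. Székelyhidi Jr., Weak solutions to the incompressible Euler equations with vortex sheet initial data, *C. R. Math.* 349 (2011).
- [V] M. Vishik, Incompressible flows of an ideal fluid with vorticity in borderline spaces of Besov type, *Ann. Sci. École Norm. Sup.* 32 (1999).
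- [W] E. Wiedemann, Existence of weak solutions for the incompressible Euler equations, *Ann. Inst. H. Poincaré C* 28 (2011).
- [Y] V. Yudovich, Uniqueness theorem for the basic nonstationary problem in the dynamics of an ideal incompressible fluid, *Math. Res. Lett.* 2 (1995).
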